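\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{scorollary}{Corollary}[section]
\newtheorem{slemma}[scorollary]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{sremarks}[scorollary]{Remarks}
\numberwithin{equation}{section}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\ee{\mathbf e}

\begin{document}

\title[Zero-cycles]{On zero-cycles of generalized Severi--Brauer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a central simple algebra over an iterated Laurent series field
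$\mathbb C((t_1))\cdots((t_r))$. We compute the Chow group of zero-cycles of
every flag variety of $A$. This group can have $p$--torsion of arbitrarily
large rank, for every prime $p$. In particular, the degree does not classify
zero-cycles on generalized Severi--Brauer varieties, which settles an open question.
\end{abstract}

\maketitle

\section{Introduction}

The Chow group of zero-cycles of a projective homogeneous variety records how
the fields over which the variety has a point are related to one another.
This point of view is developed by Krashen \cite{Kr} and
Chernousov--Merkurjev \cite{CM}. It links zero-cycles with \'etale
subalgebras, and so with tori.

Let $F$ be a field and let $A$ be a central simple $F$--algebra of index $N$.
We study the variety $X=\SB_{d_1,\dots,d_s}(A)$ of flags of right ideals of
$A$ of reduced dimensions $d_1<\dots<d_s$. These are the projective homogeneous
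varieties of $\PGL_1(A)$, and for $s=1$ they are the generalized Severi--Brauer
varieties. Put $d=\gcd(N,d_1,\dots,d_s)$. Then $X$ has a point over an
extension $L/F$ if and only if $\ind(A_L)$ divides $d$. We denote by $A_0(X)$
the kernel of the degree map $\CH_0(X)\to\ZZ$. The following problem is studied in
\cite{Kr} and is stated as Question 1.1 in \cite{RH}.

\medskip

{\it Does $A_0(X)$ vanish for every Severi--Brauer flag variety $X$?}

\medskip

The answer is positive for $d=1$ by a theorem of Panin, and in further cases
treated in \cite{Kr,CM}. The most recent results are due to C-Ramachandran and
Hogadi \cite{RH}: the group $A_0(X)$ is killed by $\gcd(d,N/d)$, and it
vanishes over local and global fields. Projective homogeneous varieties with
$A_0\neq 0$ exist for some other groups \cite{CM}. As far as we know, none was
known for $\PGL_1(A)$.

We show that the answer is negative, and we determine $A_0(X)$ completely when
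$F=k((t_1))\cdots((t_r))$, with $k$ algebraically closed of characteristic
zero. Over such a field, the $p$--primary part of $A$ is equivalent to a division
algebra which is a tensor product of symbol algebras of degrees
$p^{\mu_1}\ge p^{\mu_2}\ge\cdots$. We call the partition $\mu$ its type. Let
$c_p$ be the number of partitions of the integer $v_p(d)$ whose diagram is
contained in that of $\mu$. Our main result (Th.~\ref{theo_main}) is the formula
$$
A_0(X)\ \cong\ \bigoplus_p\ (\ZZ/p\ZZ)^{\,c_p-1}.
$$
The smallest nonzero case is the variety $\SB_4(A)$ for the algebra
$A=(t_1,t_2)_4\otimes(t_3,t_4)_2$ of degree $8$. It has points with residue fields
$F(\sqrt{t_1})$ and $F(\sqrt{t_3})$, and they are not rationally equivalent.

More generally, we get a counterexample over a finitely generated field
whenever some prime $p$ satisfies $p^2\mid d$ and $p\mid N/d$
(Cor.~\ref{cor_example}). For the remaining pairs $(N,d)$ our formula gives
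zero, and we do not decide what happens over an arbitrary field.

\medskip

A similar phenomenon appears in Beli--Gille--Lee \cite[\S 4.5]{BGL}. They observe that,
over a Laurent series field, the types of the maximal tori of a group constrain
its residues, and that this gives information on a homogeneous space which the
degrees of closed points do not give. They use it to separate rational points
from zero-cycles of degree one. We consider the anisotropic
kernel of $\PGL_1(A)$ at each closed point of $X$, in order to separate
zero-cycles of equal degree. In the example above, this kernel has a maximal
torus of cyclic type at the second point and has none at the first. The new
ingredient is a reciprocity law (Th.~\ref{theo_delta}): modulo $p$, the
normalized degree of a zero-cycle splits into a sum of invariants, one for
each type.

\medskip

The paper is organized as follows. Section \ref{sec_types} recalls the
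description of division algebras over iterated Laurent series fields by
symplectic modules, which goes back to Amitsur \cite{A} and Tignol--Amitsur
\cite{TA}. Section \ref{sec_rec} proves the reciprocity law, by an induction on
regular models in the manner of Kato \cite{Kt}. Section \ref{sec_flag} shows
that there are no other invariants. Section \ref{sec_ex} gives examples and an
application to symmetric powers. The appendix proves the index formula that we use.

The same fields were recently used by Ofek--Reichstein--Scavia \cite{ORS} to
study the degrees of closed points on torsors.

\section{Division algebras over Laurent fields and their types}\label{sec_types}

We fix an algebraically closed field $k$ of characteristic zero and a
compatible system of roots of unity in $k$. Except in section \ref{sec_ex},
all fields contain $k$. For such a field $E$, the classes $(a,b)_q\in\Br(E)$ of
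the symbol algebras are bimultiplicative and alternating, and satisfy
$(a^j,b)_{jq}=(a,b)_q$. They define a homomorphism
$\Lambda^2(E^\times)\otimes\QQ/\ZZ\to\Br(E)$.

\subsection{Laurent fields}\label{sub_laurent}

A \emph{Laurent field of rank $r$} is a field $F=k((t_1))\cdots((t_r))$,
equipped with its valuation of rank $r$. Its value group $V(F)$ is a lattice
with basis the classes of $t_1,\dots,t_r$. The group of units is divisible, so
$F^\times\otimes\QQ/\ZZ=V(F)\otimes\QQ/\ZZ$. We use two standard facts
\cite{TA,TW}.

\smallskip

\noindent (L1) By Kummer theory, the finite extensions of $F$ correspond to the
finite subgroups $J$ of $V(F)\otimes\QQ/\ZZ$. The extension $F_J$ attached to
$J$ is a Laurent field of rank $r$ and of degree $|J|$, and $V(F_J)/V(F)=J$.

\smallskip

\noindent (L2) The symbols induce an isomorphism
$\Lambda^2V(F)\otimes\QQ/\ZZ\cong\Br(F)$.

\smallskip

Another choice of uniformizers changes the basis of $V(F)$ by a unipotent
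triangular matrix, so $V(F)$ is oriented. For $g_1,\dots,g_r\in F^\times$, let
$\det_F(g_1,\dots,g_r)\in\ZZ$ be the determinant of their classes in a positive
basis. For a finite extension $L/F$, we have $\det_L=[L:F]\det_F$ on
$(F^\times)^r$.

\subsection{The type of a Brauer class}\label{sub_type}

Let $V$ be a lattice and let $\omega\in\Lambda^2V\otimes\QQ/\ZZ$. We view
$\omega$ as an alternating form on the dual lattice $V^*$, and we define
$c:V^*\to V\otimes\QQ/\ZZ$ by $\psi(c(\varphi))=\omega(\varphi,\psi)$. The
kernel of $c$ is the radical of $\omega$. Its image $M=M(\omega)$ is a finite
group with the nondegenerate alternating pairing
$\langle c(\varphi),c(\psi)\rangle=\omega(\varphi,\psi)$. Note that
$\langle x,c(\psi)\rangle=\psi(x)$ for $x\in M$. The module $M$ is unchanged
if we replace $V$ by a lattice of which it is a direct summand.

Assume that $\omega$ is $p$--primary. Then $M$ has a \emph{symplectic basis}:
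it is the orthogonal sum of subgroups $\ZZ x_i\oplus\ZZ y_i$, where $x_i$ and
$y_i$ have order $p^{\mu_i}$ and $\langle x_i,y_i\rangle=p^{-\mu_i}$. The
partition $\mu=(\mu_1\ge\mu_2\ge\cdots)$ depends only on the group $M$. We call
it the \emph{type} of $\omega$, and we put $|\mu|=\sum\mu_i$. Write
$x_i=a_i\otimes p^{-\mu_i}$ and $y_i=b_i\otimes p^{-\mu_i}$. Then
$c(\psi)=\sum_i\bigl(\psi(a_i)y_i-\psi(b_i)x_i\bigr)$, whence
\begin{equation}\label{eq_normal}
\omega=\sum_i (a_i\wedge b_i)\otimes p^{-\mu_i}.
\end{equation}

By (L2), this applies to a $p$--primary class $\alpha\in\Br(F)$ over a Laurent
field. Lemma \ref{lem_index}, with $K=k$, gives $\ind(\alpha)=|M|^{1/2}=p^{|\mu|}$.
Since $M(p^j\alpha)=p^jM(\alpha)$, we get
\begin{equation}\label{eq_powers}
\log_p\ind(p^j\alpha)=\sum_i\max(\mu_i-j,0)\qquad(j\ge0).
\end{equation}
The type is therefore determined by the indices of the multiples of $\alpha$.
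This sequence of indices is what Karpenko calls the behaviour of the algebra \cite{Ka}.

\subsection{Finite extensions}

We write $\lambda\subseteq\mu$ if $\lambda_i\le\mu_i$ for all $i$.

\begin{lemma}\label{lem_ext}
Let $F$ be a Laurent field and let $\alpha\in\Br(F)$ be $p$--primary of type
$\mu$. Put $n=|\mu|$ and $M=M(\alpha)$. Let $L=F_J$ be a finite extension and
let $\lambda$ be the type of $\alpha_L$.

\smallskip

\noindent (1) We have $\lambda\subseteq\mu$. In particular $\lambda=\mu$ if
$\ind(\alpha_L)=\ind(\alpha)$.

\smallskip

\noindent (2) If $J$ is an isotropic subgroup of $M$, then
$M(\alpha_L)\cong J^\perp/J$ and $\ind(\alpha_L)=p^n/|J|$.

\smallskip

\noindent (3) In general, $J$ contains an isotropic subgroup of $M$ of order
$p^{n-|\lambda|}$. In particular $p^{n-|\lambda|}$ divides $[L:F]$.
\end{lemma}

\begin{proof}
The lattice $V(L)^*$ is the annihilator of $J$ in $V(F)^*$, and the form
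$\alpha_L$ is the restriction of $\alpha$ to it. Put $J'=J\cap M$. The
annihilator of $M$ is $\ker(c)$, so that of $J'$ is $V(L)^*+\ker(c)$. Hence
$c(V(L)^*)=J'^\perp$ and
$$
M(\alpha_L)\cong J'^\perp/(J'\cap J'^\perp).
$$
This is a subquotient of $M$, whence (1). Assertion (2) is the case
$J=J'\subseteq J'^\perp$. For (3), let $I$ be a maximal isotropic subgroup of
$J'$. Then $|I|^2=|J'|\,|J'\cap J'^\perp|$, so that
$|M|/|I|^2=|M(\alpha_L)|=p^{2|\lambda|}$.
\end{proof}

Fix a symplectic basis of $M$, and lift the $a_i,b_i$ to $F^\times$. For
$\lambda\subseteq\mu$, the subgroup $\bigoplus_i\ZZ p^{\lambda_i}x_i$ is
isotropic. It corresponds to the field
\begin{equation}\label{eq_Flambda}
F_\lambda=F\bigl(a_i^{1/p^{\mu_i-\lambda_i}},\ i\ge1\bigr).
\end{equation}
This field has degree $p^{n-|\lambda|}$, and by (2) the class $\alpha$ has
type $\lambda$ over it.

\begin{remark}
Let $D$ be the division algebra of class $\alpha$. By the lemma, its maximal
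subfields are the fields $F_I$ with $I=I^\perp$. So the type governs the Galois
groups of the maximal tori of $\PGL_1(D)$. For example, there is a cyclic one
if $\mu=(2)$, and there is none if $\mu=(1,1)$.
\end{remark}

\section{A reciprocity law}\label{sec_rec}

In this section we fix a $p$--primary element
$\omega\in\Lambda^2\ZZ^r\otimes\QQ/\ZZ$ of type $\mu$. We put $n=|\mu|$ and fix
an integer $m$ with $0\le m\le n$. For a field $E$ and
$g=(g_1,\dots,g_r)\in(E^\times)^r$, we denote by $\omega(g)\in\Br(E)$ the image
of $\omega$ under the map $\ZZ^r\to E^\times$ defined by $g$. Let $\Pi$ be the
$\ZZ/p\ZZ$--vector space with a basis $(\ee_\lambda)$ indexed by all partitions.

\subsection{Local terms}

Let $E$ be a Laurent field of rank $r+1$, and let $g\in(E^\times)^r$ and
$f\in E^\times$. Assume that the type $\lambda$ of $\omega(g)$ satisfies
$|\lambda|\le m$.

\begin{lemma}\label{lem_div}
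The integer $\det_E(g,f)$ is divisible by $p^{n-|\lambda|}$.
\end{lemma}

\begin{proof}
We may assume that the determinant is nonzero. The $g_i$ then span a
sublattice $V_0\cong\ZZ^r$ of $V(E)$. Let $V_1$ be its saturation. The index
$[V_1:V_0]$ divides $\det_E(g,f)$. The element $\omega$ has type $\mu$ on $V_0$,
and it has type $\lambda$ on the direct summand $V_1$ of $V(E)$. By (L1), the
inclusion $V_0\subseteq V_1$ comes from an extension of Laurent fields of degree
$[V_1:V_0]$. We conclude by Lemma \ref{lem_ext}.(3).
\end{proof}

We can therefore define the local term
$$
\partial_E(g,f)=\frac{\det_E(g,f)}{p^{n-m}}\ \ee_\lambda\ \in\ \Pi .
$$
It has the following properties.

\smallskip

\noindent (P1) It is zero unless $|\lambda|=m$.

\smallskip

\noindent (P2) It depends only on the oriented lattice $V(E)$ and on the
classes of $g_1,\dots,g_r,f$. It changes sign with the orientation, and it is
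zero if these classes lie in a sublattice of rank $r$.

\subsection{Curves over $k$}

The next lemma is the reason why points of different types cannot be joined.

\begin{lemma}\label{lem_constant}
Let $C$ be a smooth connected projective $k$--curve with function field $K$.
Put $E=K((s_1))\cdots((s_j))$ and, for $x\in C(k)$,
$E_x=K_x((s_1))\cdots((s_j))$. Let $g\in(E^\times)^r$ and $\beta=\omega(g)$.
Then the type of $\beta_{E_x}$ is the same at all points $x$ such that
$\ind(\beta_{E_x})=\ind(\beta)$.
\end{lemma}

\begin{proof}
Up to a divisible subgroup, $E^\times$ is generated by $K^\times$ and the $s_h$.
Since $\Br(K)=0$, we can write $\beta=a(s)+\sum_h(\chi_h,s_h)$ as in Lemma
\ref{lem_index}. We use the notations $\Lambda$, $R$, $\chi$ of that lemma. It
applies to $K$ and to $K_x$, and gives
$$
\ind(\beta)=[\Lambda:R]^{1/2}\,|\chi(R)|,\qquad
\ind(\beta_{E_x})=[\Lambda:R]^{1/2}\,|\rho_x\chi(R)|,
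$$
where $\rho_x:K^\times\otimes\QQ/\ZZ\to K_x^\times\otimes\QQ/\ZZ$ is the
restriction. If the two indices agree, then $\rho_x$ is injective on $\chi(R)$.

The class $p^i\beta$ is given by the data $p^ia$ and $p^i\chi$. The radical of
$p^ia$ is $R_i=\{l\in\Lambda\mid p^il\in R\}$, and
$(p^i\chi)(R_i)\subseteq\chi(R)$. So $\rho_x$ is injective on $(p^i\chi)(R_i)$,
and Lemma \ref{lem_index} gives $\ind(p^i\beta_{E_x})=\ind(p^i\beta)$ for all
$i\geq 0$. By \eqref{eq_powers}, the type of $\beta_{E_x}$ does not depend on $x$.
\end{proof}

\subsection{Curves over a Laurent field}

We need only the case $j=0$ of the next statement. The extra variables serve
for the induction.

\begin{proposition}\label{prop_rec}
Let $0\le j\le r$ and let $\kappa$ be a Laurent field of rank $r-j$. Let $C$ be
a regular integral projective $\kappa$--curve with function field $K$. Put
$E=K((s_1))\cdots((s_j))$. For a closed point $x\in C$, consider the Laurent
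field $E_x=K_x((s_1))\cdots((s_j))$ of rank $r+1$. Let $g\in(E^\times)^r$ and
$f\in E^\times$, and assume that the index of $\omega(g)\in\Br(E)$ divides $p^m$.
Then almost all the terms $\partial_{E_x}(g,f)$ vanish, and
$$
\sum_{x\in C}\partial_{E_x}(g,f)=0 .
$$
\end{proposition}

\begin{proof}
The local terms are defined, since the index of $\omega(g)$ over $E_x$ divides
$p^m$. Each of the elements $g_1,\dots,g_r,f$ is the product of an element of
$K^\times$, a monomial in the $s_h$, and a unit with residue $1$ in $K$. The
last factor is divisible and has trivial class in each $V(E_x)$, so we may drop
it. We denote by $u_0,\dots,u_r\in K^\times$ the first factors. If they are all
units at $x$, then $\partial_{E_x}(g,f)=0$ by (P2). We now argue by induction on
the rank of $\kappa$.

\smallskip

\noindent{\it Case $\kappa=k$.} Expanding the determinant, we find integers
$m_i$, independent of $x$, such that
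$\det_{E_x}(g,f)=\sum_i m_i\ord_x(u_i)$. Principal divisors have degree zero, so
\begin{equation}\label{eq_sum}
\sum_{x}\ \det{}_{E_x}(g,f)/p^{n-m}=0 .
\end{equation}
By Lemma \ref{lem_div}, a term of this sum is divisible by $p$ unless
$\omega(g)$ has index $p^m$ over $E_x$. At such a point, the indices over $E$
and over $E_x$ agree. By Lemma \ref{lem_constant}, all these points have the
same type $\lambda$. So $\sum_x\partial_{E_x}(g,f)$ is the product of
\eqref{eq_sum} by $\ee_\lambda$, and is zero.

\smallskip

\noindent{\it Case $\kappa=\kappa'((t))$.} We choose a regular projective model
$\mathcal C$ of $C$ over $\kappa'[[t]]$ on which the union $Z$ of the reduced
special fibre and of the supports of the divisors of the $u_i$ has strict normal
crossings. Such a model exists by resolution of singularities for excellent
surfaces \cite[8.3.51, 9.2.26]{Li}.

Let $Y$ be an irreducible component of $Z$ and let $P$ be a closed point of $Y$.
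We attach to $(Y,P)$ a Laurent field $E_{Y,P}$ of rank $r+1$ containing $E$.

If $Y$ is horizontal, it is the closure of a closed point $x\in C$. Being
regular, it is the spectrum of the discrete valuation ring of $\kappa(x)$, and
$P$ is its only closed point. We put $E_{Y,P}=E_x$. The points $x$ which do not
arise in this way have local term zero.

If $Y$ is vertical, it is a regular projective $\kappa'$--curve. We identify the
completion of $K$ along $Y$ with $\kappa'(Y)((z))$, as a $k$--algebra, and we put
$$
E_{Y,P}=\kappa'(Y)_P((z))((s_1))\cdots((s_j)).
$$
The field $\kappa'(Y)((z))((s_1))\cdots((s_j))$ contains $E$, so the index of
$\omega(g)$ over it divides $p^m$. The induction hypothesis, for the curve $Y$
and the $j+1$ variables $z,s_1,\dots,s_j$, gives
$\sum_{P\in Y}\partial_{E_{Y,P}}(g,f)=0$. It follows that
\begin{equation}\label{eq_flags}
\sum_{x\in C}\partial_{E_x}(g,f)=\sum_{(Y,P)}\partial_{E_{Y,P}}(g,f).
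\end{equation}

We now fix a closed point $P$ of $\mathcal C$ and a component $Y$ through it.
Choose regular parameters $y,z$ at $P$ such that, locally, $Y=\{z=0\}$ and
$Z\subseteq\{yz=0\}$. Then
$$
V(E_{Y,P})=V(\kappa'(P))\oplus\ZZ y\oplus\ZZ z\oplus\ZZ s_1\oplus\dots\oplus\ZZ s_j
$$
as an oriented lattice. Each $u_i$ can be written as $w_i\,y^{a_i}z^{b_i}$ with
$w_i$ a unit at $P$. Its class in this lattice is $(w_i(P),a_i,b_i,0,\dots,0)$.

If $Y$ is the only component of $Z$ through $P$, then all the $a_i$ vanish, and
the term of $(Y,P)$ is zero by (P2). Otherwise there is exactly one other
component $Y'=\{y=0\}$ through $P$. The lattice $V(E_{Y',P})$ has the same
description, with the same classes for $g$ and $f$, but with $y$ and $z$ in the
opposite order. By (P2), the terms of $(Y,P)$ and $(Y',P)$ cancel. So the right
side of \eqref{eq_flags} is zero.
\end{proof}

\subsection{The refined degree}

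Let $F=k((t_1))\cdots((t_r))$ and $\alpha=\omega(t_1,\dots,t_r)$. By (L2), every
$p$--primary class of $\Br(F)$ has this form for a suitable $\omega$. Let $L/F$ be a finite
extension such that $\ind(\alpha_L)$ divides $p^m$, and let $\lambda$ be the type
of $\alpha_L$. We put
$$
\delta(L)=\frac{[L:F]}{p^{n-m}}\ \ee_\lambda\ \in\ \Pi .
$$
By Lemma \ref{lem_ext}.(3), this is defined, and it is zero unless
$|\lambda|=m$. For a finite extension $L'/L$, we have
\begin{equation}\label{eq_tower}
\delta(L')=[L':L]\,\delta(L).
\end{equation}
Indeed, if $[L':L]$ is prime to $p$, then the index and the type do not change.
Otherwise both sides are zero.

\begin{theorem}\label{theo_delta}
Let $X$ be a proper $F$--scheme such that $\ind(\alpha_{F(y)})$ divides $p^m$
for every point $y\in X$. Then the assignment $x\mapsto\delta(F(x))$ on closed
points induces a homomorphism $\delta:\CH_0(X)\to\Pi$.
\end{theorem}

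\begin{proof}
Let $C$ be the normalization of an integral curve of $X$ and let
$f\in K^\times$, where $K=F(C)$. By \eqref{eq_tower}, it is enough to show that
$$
\sum_{x\in C}\ord_x(f)\,\delta(F(x))=0 .
$$
We have $V(K_x)=V(F(x))\oplus\ZZ$. So $\alpha$ has the same type over $K_x$ and
over $F(x)$, and $\det_{K_x}(t_1,\dots,t_r,f)=[F(x):F]\ord_x(f)$. The term at $x$
is therefore $\partial_{K_x}(t,f)$. Since $\ind(\alpha_K)$ divides $p^m$, we
conclude by Proposition \ref{prop_rec} with $j=0$.
\end{proof}

\section{Zero-cycles on flag varieties}\label{sec_flag}

Let $A$ be a central simple algebra over a field $F$, and let
$X=\SB_{d_1,\dots,d_s}(A)$ and $d$ be as in the introduction. Let $L/F$ be a
finite extension such that $\ind(A_L)$ divides $d$. The group $A_L^\times$ acts
transitively on $X(L)$ and is open in an affine space, so any two points of
$X(L)$ lie on a rational curve. They have the same image in $\CH_0(X)$, which we
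denote by $[L]$. For a finite extension $L'/L$, we have $[L']=[L':L]\,[L]$.

From now on $F$ is a Laurent field. In \S\ref{sub_gen} and \S\ref{sub_rel} we
assume that the class $\alpha$ of $A$ is $p$--primary, of type $\mu$. We put
$M=M(\alpha)$, $n=|\mu|$ and $d=p^m$.

\subsection{Generators}\label{sub_gen}

We say that an extension $L/F$ is \emph{minimal} if $[L:F]=p^{n-m}$ and
$\ind(\alpha_L)=p^m$. Its type is that of $\alpha_L$. By Lemma \ref{lem_ext},
the minimal extensions are the fields $F_I$, where $I\subseteq M$ is isotropic
of order $p^{n-m}$. Their types are the partitions $\lambda\subseteq\mu$ of $m$,
and all of these occur by \eqref{eq_Flambda}.

\begin{lemma}\label{lem_gen}
The group $\CH_0(X)$ is generated by the classes $[L]$ of the minimal extensions.
\end{lemma}

\begin{proof}
Let $x$ be a closed point of $X$, with $F(x)=F_J$. By Lemma \ref{lem_ext}.(3),
$J$ contains an isotropic subgroup of $M$ of order at least $p^{n-m}$, hence one,
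say $I$, of order exactly $p^{n-m}$. The class of $x$ is a multiple of $[F_I]$.
\end{proof}

\subsection{Relations}\label{sub_rel}

Let $\ell\subseteq M$ be a subgroup of order $p$. Its \emph{level} is the largest
integer $h$ such that $\ell\subseteq p^{h-1}M$. Write $\ell=\ZZ p^{h-1}x$, so that
$x$ has order $p^h$. We have $p^{h-1}x\notin p^hM=M[p^h]^\perp$. Hence the
elements $y\in M[p^h]$ with $\langle p^{h-1}x,y\rangle=0$ form a proper subgroup
of $M[p^h]$.

Let $y\in M[p^h]$ lie outside this subgroup. Then $\ZZ x\oplus\ZZ y$ is an
orthogonal summand of $M$. After multiplying $y$ by a unit, we can complete
$(x,y)$ to a symplectic basis in which it is the pair $(x_i,y_i)$, where $i$ is
the last index such that $\mu_i=h$. By Lemma \ref{lem_ext}.(2), the type of
$\alpha$ over $F_\ell$ is the partition $\mu^{(h)}$ obtained from $\mu$ by
lowering $\mu_i$ by one. The subgroup $\ZZ p^{h-1}y$ also has level $h$.

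\begin{proposition}\label{prop_same}
Two minimal extensions of the same type have the same class in $\CH_0(X)$.
\end{proposition}

\begin{proof}
We argue by induction on $n-m$, for all Laurent fields at once. If $n=m$, the
only minimal extension is $F$. Assume that $n>m$ and fix a partition
$\lambda\subseteq\mu$ of $m$.

Let $h$ be a part of $\mu$ such that $\lambda\subseteq\mu^{(h)}$, and let $\ell$
be a subgroup of order $p$ and level $h$. The minimal extensions of $F$ which
contain $F_\ell$ are the minimal extensions of $F_\ell$ for $X_{F_\ell}$. Some of
them have type $\lambda$. By the induction hypothesis, these all have the same
class in $\CH_0(X_{F_\ell})$, hence the same class $z(\ell)\in\CH_0(X)$.

\smallskip

\noindent{\it Step 1: for $x,y$ as above, $z(\ZZ p^{h-1}x)=z(\ZZ p^{h-1}y)$.}
We use the symplectic basis with $(x_i,y_i)=(x,y)$, so that
$\alpha=\sum_l(a_l,b_l)_{p^{\mu_l}}$ by \eqref{eq_normal}. Put $a=a_i$, $b=b_i$,
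$q=p^h$ and $e=p^{h-\lambda_i}$. We have $e>1$ because
$\lambda\subseteq\mu^{(h)}$. Let
$$
L_0=F\bigl(a_l^{1/p^{\mu_l-\lambda_l}},\ l\ne i\bigr).
$$
The fields $L_0(a^{1/e})$ and $L_0(b^{1/e})$ have degree $e$ over $L_0$ and are
minimal of type $\lambda$. Their classes are $z(\ZZ p^{h-1}x)$ and
$z(\ZZ p^{h-1}y)$ respectively.

Let $C$ be the regular projective $L_0$--curve with function field $L_0(s,w)$,
where $w^e=as^q+b$. The Steinberg relation gives $(u,v)_q=(u+v,v/u)_q$. Over
$L_0(C)$ we therefore have
$$
(a,b)_q=(as^q,b)_q=(as^q+b,\,b/a)_q=(w,\,b/a)_{p^{\lambda_i}} .
$$
For $l\neq i$, the $l$-th symbol has index dividing $p^{\lambda_l}$ over $L_0$.
So the index of $\alpha$ over $L_0(C)$ divides $p^m$, and there is an
$F$--morphism $C\to X$. Since $e$ divides $q$, the function $s$ on $C$ has one
simple zero, with residue field $L_0(b^{1/e})$, and one simple pole, with residue
field $L_0(a^{1/e})$. Hence $[L_0(a^{1/e})]=[L_0(b^{1/e})]$.

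\smallskip

\noindent{\it Step 2: $z(\ell)$ depends only on $h$.} Let $\ell=\ZZ p^{h-1}x$ and
$\ell'=\ZZ p^{h-1}x'$ both have level $h$. The group $M[p^h]$ is not the union of
two proper subgroups. So there is $y\in M[p^h]$ which is orthogonal neither to
$\ell$ nor to $\ell'$. By Step 1, $z(\ell)=z(\ZZ p^{h-1}y)=z(\ell')$.

\smallskip

\noindent{\it Step 3: conclusion.} Fix a symplectic basis of $M$ and the
corresponding field $F_\lambda$ of \eqref{eq_Flambda}. Let $L=F_I$ be minimal of
type $\lambda$. Choose $\ell\subseteq I$ of order $p$, and let $h$ be its level.
Lemma \ref{lem_ext}.(1), applied over $F_\ell$, gives $\lambda\subseteq\mu^{(h)}$.
So $\lambda_i<h$ for the last index $i$ with $\mu_i=h$. It follows that
$F_\lambda$ contains $F_{\ell'}$, where $\ell'=\ZZ p^{h-1}x_i$ has level $h$. By
Step 2, $[L]=z(\ell)=z(\ell')=[F_\lambda]$.
\end{proof}

\begin{lemma}\label{lem_ptors}
Let $\lambda,\lambda'\subseteq\mu$ be partitions of $m$. Then
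$p\,[F_\lambda]=p\,[F_{\lambda'}]$.
\end{lemma}

\begin{proof}
Suppose first that $\nu=\lambda\cap\lambda'$ has size $m-1$. Then $F_\nu$ has
degree $p$ over both $F_\lambda$ and $F_{\lambda'}$, so both sides equal $[F_\nu]$.

In general, if $\lambda\ne\lambda'$, we remove from the diagram of $\lambda$ a
maximal box of $\lambda\setminus\lambda'$ and we add a minimal box of
$\lambda'\setminus\lambda$. We get a partition of $m$ contained in $\mu$. It
shares $m-1$ boxes with $\lambda$, and it has a larger intersection with
$\lambda'$ than $\lambda$ has. We conclude by induction.
\end{proof}

\subsection{The Chow group}

\begin{theorem}\label{theo_main}
Let $F=k((t_1))\cdots((t_r))$, where $k$ is algebraically closed of
characteristic zero. Let $A$ be a central simple $F$--algebra and let
$X=\SB_{d_1,\dots,d_s}(A)$. Put $d=\gcd(\ind A,d_1,\dots,d_s)$. For each prime
$p$, let $c_p$ be the number of partitions of $v_p(d)$ contained in the type of
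the $p$--primary component of $[A]$.

\smallskip

\noindent (1) We have $A_0(X)\cong\bigoplus_p(\ZZ/p\ZZ)^{c_p-1}$.

\smallskip

\noindent (2) A zero-cycle of degree zero on $X$ is rationally equivalent to zero
if and only if, for each prime $p$, it is killed by the homomorphism $\delta$
attached to the $p$--primary component of $[A]$ and to $m=v_p(d)$.
\end{theorem}

\begin{proof}
At every point of $X$ the index of $A$ divides $d$, so Theorem \ref{theo_delta}
applies for each $p$. By \eqref{eq_tower}, it sends $[L]$ to $\delta(L)$.

Assume first that $[A]$ is $p$--primary. By Lemma \ref{lem_gen} and Proposition
\ref{prop_same}, $\CH_0(X)$ is generated by the $c_p$ classes $[F_\lambda]$,
where $\lambda\subseteq\mu$ runs over the partitions of $m$. They all have the
same degree. If $\lambda^0$ is one of these partitions, $A_0(X)$ is therefore
generated by the $c_p-1$ elements $[F_\lambda]-[F_{\lambda^0}]$ with
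$\lambda\ne\lambda^0$. They are killed by $p$ (Lemma \ref{lem_ptors}), and their
images $\ee_\lambda-\ee_{\lambda^0}$ under $\delta$ are linearly independent.
Hence $\delta$ is injective on $A_0(X)$, and $A_0(X)\cong(\ZZ/p\ZZ)^{c_p-1}$.

In general, $A_0(X)$ is a torsion group, since $A_0$ vanishes over a splitting
field of $A$. Fix $p$, and let $F'/F$ be an extension of degree prime to $p$
which splits the other primary components of $[A]$. By Lemma \ref{lem_ext}, the
type of the $p$--component is the same over $F$ and over $F'$. Let
$\pi:X_{F'}\to X$ be the projection. By the first case, $A_0(X_{F'})$ is
isomorphic to $(\ZZ/p\ZZ)^{c_p-1}$. Since $\pi_*\pi^*=[F':F]$, the map $\pi_*$
sends this group onto the $p$--primary part of $A_0(X)$. Moreover
$\delta\circ\pi_*=[F':F]\,\delta$ is injective on it. So $\pi_*$ is an
isomorphism onto that $p$--primary part, on which $\delta$ is injective. Both
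assertions follow.
\end{proof}

\section{Examples and applications}\label{sec_ex}

\begin{scorollary}\label{cor_example}
Let $d$ be a divisor of $N$ and put $e=N/d$. Assume that a prime $p$ satisfies
$p^2\mid d$ and $p\mid e$. Let $F_0=k_0(t_1,t_2,t_3,t_4)$, where $k_0$ is a field
of characteristic zero containing the $N$-th roots of unity. Consider the
division algebra of degree $N$
$$
D=(t_1,t_2)_{N/p}\otimes(t_3,t_4)_p
$$
and the variety $X=\SB_d(D)$. Then $X$ has points over the two fields
$$
L_1=F_0\bigl(t_1^{1/e}\bigr),\qquad L_2=F_0\bigl(t_1^{p/e},\,t_3^{1/p}\bigr)
$$
of degree $e$, and $[L_1]-[L_2]$ is a nonzero element of $A_0(X)$.
\end{scorollary}

\begin{proof}
Over $L_1$, the class of $D$ is $(t_1^{1/e},t_2)_{d/p}+(t_3,t_4)_p$. Over $L_2$,
it is $(t_1^{p/e},t_2)_d$. So $X$ has points over both fields. We extend scalars
to $F=k((t_1))\cdots((t_4))$, where $k$ is an algebraic closure of $k_0$. The
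algebra $D$ is a division algebra over $F$, and each $L_i\otimes_{F_0}F$ is a
field. Put $m=v_p(d)\ge2$. The $p$--component of $D$ has type $(m-1,1)$ over
$L_1\otimes F$ and type $(m)$ over $L_2\otimes F$. Therefore $\delta$ sends
$[L_1]-[L_2]$ to
$$
\frac{e}{p^{v_p(e)}}\,\bigl(\ee_{(m-1,1)}-\ee_{(m)}\bigr)\ne0 . \qedhere
$$
\end{proof}

For a central simple algebra of degree $N$, the $N$-th symmetric power of the
Severi--Brauer variety is rational \cite{KS}. The analogous statement for
generalized Severi--Brauer varieties fails, even stably.

\begin{scorollary}
With the notations of Corollary \ref{cor_example}, the variety $\Sym^e(X)$ is
unirational over $F_0$ but is not retract rational. In particular it is not
stably rational.
\end{scorollary}

\begin{proof}
The variety $X_{L_i}$ is projective homogeneous and has a rational point, so it
is rational. Its Weil restriction to $F_0$ is rational too, and the natural map
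$R_{L_i/F_0}(X_{L_i})\to\Sym^e(X)$ is dominant. This proves unirationality. It
also shows that, for $i=1,2$, the rational points of $\Sym^e(X)$ whose associated
cycle has class $[L_i]$ are Zariski dense.

Suppose that $\Sym^e(X)$ is retract rational. Then it has a dense open subset in
which any two rational points are joined by a morphism
$\mathbb P^1\to\Sym^e(X)$. In characteristic zero, such a morphism defines a
family of zero-cycles on $X$ parametrized by $\mathbb P^1$ \cite[th. 6.8]{SV}.
We would get $[L_1]=[L_2]$, which contradicts Corollary \ref{cor_example}.
\end{proof}

\begin{sremarks}
(a) Over $k((t_1))\cdots((t_4))$, the group $A_0(X)$ of Corollary
\ref{cor_example} is exactly $\ZZ/p\ZZ$. Four variables are needed among Laurent
fields: for $r\le3$ every type has at most one part, so $A_0(X)=0$.

\smallskip

\noindent (b) Let $A=\bigotimes_{i=1}^m(t_{2i-1},t_{2i})_{p^m}$ over
$k((t_1))\cdots((t_{2m}))$. Its type contains every partition of $m$. So the rank
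of $A_0(\SB_{p^m}(A))$ is the number of partitions of $m$ minus one, which is unbounded.

\smallskip

\noindent (c) The case $p=2$, $N=8$, $d=4$ can be checked in another way.
Rost--Serre--Tignol \cite{RST} attach to an algebra of degree $4$, over a field
containing $\sqrt{-1}$, a $4$--fold Pfister form. It is hyperbolic for a cyclic
algebra, and it is $\langle\!\langle a,b,a',b'\rangle\!\rangle$ for
$(a,b)_2\otimes(a',b')_2$. Applied to the endomorphism algebra of the
tautological ideal on $X$, it gives an unramified class of degree $4$ modulo $2$.
The value of this class on $[L_1]-[L_2]$ is
$(t_1)\cup(t_2)\cup(t_3)\cup(t_4)\neq0$. The reciprocity law of section
\ref{sec_rec} requires no such cohomological invariant.
\end{sremarks}

\section{Appendix: the index of a Brauer class over iterated Laurent series}

The following formula belongs to the theory of tame division algebras over
henselian fields \cite{JW,TW}. We give a direct proof of the form used in
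\S\ref{sub_type} and in Lemma \ref{lem_constant}.

Let $K$ be a field containing $k$ such that $\Br(K')=0$ for every finite
extension $K'/K$. This holds for $k$, for $k((\pi))$ and for the function field
of a $k$--curve. Put $E=K((s_1))\cdots((s_j))$. Given
$a\in\Lambda^2\ZZ^j\otimes\QQ/\ZZ$ and
$\chi_1,\dots,\chi_j\in K^\times\otimes\QQ/\ZZ$, we consider the class
$$
\beta=a(s)+\sum_h(\chi_h,s_h)\in\Br(E),
$$
where $(u\otimes\frac1q,\,s)$ stands for $(u,s)_q$. We view $a$ as an alternating
form on the dual lattice $\Lambda$ of $\ZZ^j$, and we denote by $R$ its radical.
We define $\chi:\Lambda\to K^\times\otimes\QQ/\ZZ$ by $\chi(l)=\sum_hl_h\chi_h$.

\begin{slemma}\label{lem_index}
We have $\ind(\beta)=[\Lambda:R]^{1/2}\,|\chi(R)|$.
\end{slemma}

\begin{proof}
{\it Upper bound.} We replace the $s_h$ by monomials forming another basis of
$\ZZ^j$, so that $a=\sum_{i\le b}q_i\,s_{2i-1}\wedge s_{2i}$, where
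$q_i\in\QQ/\ZZ$ has order $n_i$. Then $[\Lambda:R]=\prod n_i^2$. The group
$\chi(R)$ is generated by the $n_i\chi_{2i-1}$, the $n_i\chi_{2i}$ and the
$\chi_h$ with $h>2b$. It dies over a Kummer extension $K'/K$ of degree
$|\chi(R)|$. Over $K'$ we can write $\chi_{2i-1}=u_i\otimes q_i$ and
$\chi_{2i}=v_i\otimes q_i$. As $\Br(K')=0$, the class $\beta$ becomes the image of
$$
\sum_i\ (v_is_{2i-1}\wedge u_i^{-1}s_{2i})\otimes q_i ,
$$
whose index divides $\prod n_i$. This gives the inequality $\le$.

\smallskip

\noindent{\it Lower bound.} The absolute Galois group of $E$ is
$\Gamma=\Gamma_K\times\widehat\Lambda$, where
$\widehat\Lambda=\Lambda\otimes\widehat\ZZ$, and the Kummer character of $s_h$ is
the $h$-th coordinate. We identify $\Br(E)$ with $H^2(\Gamma,\QQ/\ZZ)$ and
$K^\times\otimes\QQ/\ZZ$ with the character group of $\Gamma_K$. Let $\xi$ be a
cocycle representing $\beta$. For $\gamma\in\Gamma$ and $l\in\widehat\Lambda$,
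the element $B(\gamma,l)=\xi(\gamma,l)-\xi(l,\gamma)$ depends only on $\beta$,
because $l$ is central. Symbols are cup products, so that, up to a global sign,
$$
B\bigl((\sigma,l'),l\bigr)=a(l',l)+\chi(l)(\sigma).
$$

Let $\Gamma'\subseteq\Gamma$ be an open subgroup on which $\beta$ vanishes. Put
$\Lambda'=\Gamma'\cap\widehat\Lambda$, let $\Gamma''$ be the image of $\Gamma'$ in
$\Gamma_K$, and let $\widehat R$ be the closure of $R$. Then $B$ vanishes on
$\Gamma'\times\Lambda'$. In particular $\Lambda'$ is isotropic for $a$, so
$$
[\widehat\Lambda:\Lambda'+\widehat R]\ge[\Lambda:R]^{1/2}.
$$
For $l\in\Lambda'\cap\widehat R$, the character $\chi(l)$ vanishes on $\Gamma''$, so
$$
[\Gamma_K:\Gamma'']\ge|\chi(\Lambda'\cap\widehat R)| .
$$
Finally,
$[\widehat R:\Lambda'\cap\widehat R]\ge|\chi(R)|\big/|\chi(\Lambda'\cap\widehat R)|$.
The product of the three left sides is $[\Gamma:\Gamma']$. Hence every finite
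splitting field of $\beta$ has degree at least $[\Lambda:R]^{1/2}|\chi(R)|$.
\end{proof}

\end{document}
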